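\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,mathtools,fullpage,hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\dm}{\mathrm{DM}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\newcommand{\git}{/\!\!/}

\newtheorem{Teo}{Theorem}[section]
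\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Remark}[Teo]{Remark}

\begin{document}
\title{Stable quasimaps to algebraic stacks without a good moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be an algebraic stack, locally of finite type with affine diagonal, in which every point specializes to a point with reductive stabilizer. Fix a dense open substack which is proper and Deligne--Mumford. We prove that stable quasimaps to $\cX$ form a separated Deligne--Mumford stack with proper irreducible components if and only if $\cX$ is S-complete and $\Theta$-reductive. No quotient presentation, good moduli space, line bundle or quasi-compactness is required. In the presence of a polarization, the quasimaps of a fixed class form a proper stack. This extends a theorem of Di Lorenzo and Inchiostro. Examples show that the polarization and the hypothesis on stabilizers cannot be omitted.
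\end{abstract}
\maketitle

\section{Introduction}

A family of varieties, sheaves or torsors over a curve is a morphism from the curve to an algebraic stack $\cX$. To compactify the moduli of such families, one has to decide how the morphism should degenerate together with its source. Suppose that $\cX$ has an open substack $\cX_\dm$ which is proper and Deligne--Mumford. One can then try to compactify by \emph{quasimaps}, which leave $\cX_\dm$ at finitely many points only. This has been done in the following cases:
\begin{enumerate}
\item for $\cX=\cX_\dm$ with projective coarse space, by Kontsevich and by Abramovich and Vistoli \cite{Kon,AV};
\item for $\cX=[\spec(A)/G]$ and $\cX_\dm$ a GIT stable locus, by Cheong, Ciocan-Fontanine, Kim and Maulik \cite{CKM,CCK};
\item for certain stacks of sheaves, by Nesterov \cite{Nes};
\item for a quotient stack $\cX$ with a projective good moduli space, and $\cX_\dm$ the relative semistable locus of a line bundle, by Di Lorenzo and Inchiostro \cite[Theorems 1.2 and 3.25]{DLI}.
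\end{enumerate}
The last result is the closest to ours. Its proof embeds $\cX$ in a stack as in (2), and this uses each of the hypotheses. In this paper we replace them by two valuative conditions, and we show that these conditions are also necessary.

\medskip

Let $\cX$ be locally of finite type with affine diagonal, over an algebraically closed field $k$ of characteristic $0$, and let $\cX_\dm\subseteq\cX$ be open, proper and Deligne--Mumford. For an algebraically closed field $\Omega\supseteq k$, \emph{S-equivalence} is the equivalence relation on $\cX(\Omega)$ generated by specialization in $\cX_\Omega$. A map from a curve to $\cX$ is \emph{S-trivial} if, over every algebraically closed extension of its ground field, the images of all the points of the curve are S-equivalent.

\begin{Def}\label{def_qmap}
An $n$-marked \emph{quasimap} of genus $g$ consists of a twisted curve $(\cC,\Sigma_1,\ldots,\Sigma_n)$ of genus $g$ and a representable morphism $\phi\colon\cC\to\cX$ sending the generic points, the nodes and the markings to $\cX_\dm$. The points of $\cC\smallsetminus\phi^{-1}(\cX_\dm)$ are its \emph{base points}. Put $\omega^{\log}=\omega_\cC(\sum\Sigma_i)$. The quasimap is \emph{stable} if, for every irreducible component $T\subseteq\cC$:
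\begin{enumerate}
\item if $\deg\omega^{\log}|_T<0$, then $\phi|_T$ is not S-trivial;
\item if $\deg\omega^{\log}|_T=0$, then $\phi|_T$ is not \emph{constant}, that is, it does not factor through a residual gerbe of $\cX_\dm$.
\end{enumerate}
We write $\cQ_{g,n}(\cX,\cX_\dm)$ for the stack of families of stable quasimaps.
\end{Def}

When $\cX$ has a good moduli space, two points are S-equivalent exactly when they have the same image in it. So in case (4) this is the stability of \cite[\S3]{DLI}.

We call $\cX$ \emph{locally reductive} if every $k$-point specializes to a $k$-point with reductive stabilizer; the latter need not be closed. We say that \emph{stable limits exist} if every stable quasimap over the generic point of a smooth curve germ over $k$ acquires a stable limit after a finite base change. Our main theorem is the following.

\begin{Teo}\label{teo_main}
Assume that $\cX$ is locally reductive.
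\begin{enumerate}
\item If $\cX$ is S-complete and $\Theta$-reductive, then $\cQ_{g,n}(\cX,\cX_\dm)$ is a separated Deligne--Mumford stack, locally of finite type, and each of its irreducible components is proper.
\item Conversely, if $\cX_\dm$ is dense and stable limits exist, then $\cX$ is S-complete and $\Theta$-reductive.
\end{enumerate}
\end{Teo}

Thus every bounded family of stable quasimaps has proper closure. For stacks of finite type no assumption on the stabilizers is needed.

\begin{Cor}\label{cor_ft}
If $\cX$ is of finite type and $\cX_\dm$ is dense, the following are equivalent:
\begin{enumerate}
\item $\cX$ has a proper good moduli space;
\item every $\cQ_{g,n}(\cX,\cX_\dm)$ is a separated Deligne--Mumford stack, locally of finite type, with proper irreducible components;
\item stable limits exist.
\end{enumerate}
\end{Cor}

The \emph{class} of a quasimap is the homomorphism $\beta\colon\Pic(\cX)\to\mathbb Q$ sending $\cL$ to $\deg\phi^*\cL$. It bounds the quasimap as soon as the pair $(\cX,\cX_\dm)$ has a polarization in the sense of Definition \ref{def_pol}. A polarization exists in case (4), and it continues to exist if $\cX$ is not a quotient stack.

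\begin{Teo}\label{teo_pol}
Let $\cX$ be as in Theorem \ref{teo_main}(1), with a polarization $\cL$. The stable $n$-marked quasimaps of genus $g$ with $\deg\phi^*\cL\le d$ form a proper Deligne--Mumford stack. In particular the stack $\cQ_{g,n}(\cX,\cX_\dm,\beta)$ of those of class $\beta$ is proper. If $\cX$ is smooth, it has a perfect obstruction theory.
\end{Teo}

One might hope that S-completeness and $\Theta$-reductivity alone make $\cQ_{g,n}(\cX,\cX_\dm,\beta)$ proper. This fails in three ways.

\begin{Teo}\label{teo_sharp}
There are S-complete and $\Theta$-reductive stacks, with $\cX_\dm$ dense, of each of the following kinds.
\begin{enumerate}
\item $\cX=[\bA^r/\Gm^{r-3}]$ has a point as good moduli space, and some $\cQ_{0,2}(\cX,\cX_\dm,\beta)$ is not of finite type.
\item $\cX=\cX_\dm$, and a connected component of $\cQ_{0,0}(\cX,\cX_\dm)$ is not of finite type.
\item $\cX_\dm=\bP^1$, and stable limits do not exist.
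\end{enumerate}
\end{Teo}

By (1), the projectivity of the coarse space of $\cX_\dm$, which follows from \cite[Assumption 3.1]{DLI}, must also be assumed in the simplified statement \cite[Theorem 1.2]{DLI}. By (3), local reductivity cannot be removed from Theorem \ref{teo_main}. Stacks of sheaves are usually not locally reductive, so we do not recover the results of \cite{Nes}. We also do not treat $\epsilon$-stability.

\subsection{First applications}
The first application removes the quotient hypothesis from \cite[Theorem 1.3]{DLI} and allows non-projective good moduli spaces.

\begin{Cor}\label{cor_enl}
Let $\cX$ be of finite type with a proper good moduli space $X$, and let $U\subseteq X$ be a dense open subset whose preimage $\cU$ is Deligne--Mumford. Let $\widetilde\cX_\dm\subseteq\widetilde\cX\supseteq\cX$ be the enlargement of \cite[Theorem 1.7]{DLI}. The stable quasimaps from smooth curves to $\cX$ which send the generic point and the markings to $\cU$ form an open substack of $\cQ_{g,n}(\widetilde\cX,\widetilde\cX_\dm)$. The irreducible components of the latter are proper. If $X$ is projective, so is the coarse space of $\widetilde\cX_\dm$, and each $\cQ_{g,n}(\widetilde\cX,\widetilde\cX_\dm,\beta)$ is proper.
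\end{Cor}

The second concerns the stack of boundary polarized Calabi--Yau pairs of \cite{ABB}. Its irreducible components are often not quasi-compact, and a good moduli space need not exist.

\begin{Cor}\label{cor_cy}
Let $\cX$ be a closed substack of the stack of boundary polarized Calabi--Yau pairs of any dimension. Let $\cX_\dm\subseteq\cX$ be open, proper and Deligne--Mumford, such as the KSBA locus in \cite{BL}. Then $\cQ_{g,n}(\cX,\cX_\dm)$ is a separated Deligne--Mumford stack with proper irreducible components.
\end{Cor}

In \cite[Theorem 1.4]{DLI} the pairs have dimension at most two and bounded index, and $\cX\smallsetminus\cX_\dm$ has codimension at least two. Inchiostro and Zhao \cite{IZ} have since constructed projective moduli of log Calabi--Yau fibrations over curves, using birational geometry in place of a target stack. Corollary \ref{cor_cy} says nothing about projectivity or about boundedness for fixed invariants. Its interest is that it follows formally from the properties of $\cX$.

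\subsection{Organization of the paper}
As in \cite[\S4]{CKM}, limits are constructed by regularizing the quasimap, taking a stable limit in $\cX_\dm$, and contracting rational tails. The new point is that each step takes place in a single \'etale chart $[\spec(A)/\GL_N]\to\cX$, which depends on the step. Section \ref{sec_charts} produces these charts. Section \ref{sec_qmaps} proves Theorem \ref{teo_main}(1). There we work over valuation rings of any finite rank, which replaces a boundedness argument. Section \ref{sec_pol} treats polarized targets and the applications. Section \ref{sec_conv} proves the converse, and Section \ref{sec_ex} contains the examples.

\subsection{Conventions}
We write $X_\dm$ for the coarse space of $\cX_\dm$, and $C$ for that of a twisted curve $\cC$. Put $\Theta=[\bA^1/\Gm]$. A \emph{filtration} of $x\in\cX(B)$ is a morphism $F\colon\Theta_B\to\cX$ with an isomorphism $F(1)\cong x$, and $F(0)$ is its \emph{center}. For a DVR $R$ with uniformizer $\pi$, put $\ST_R=[\spec(R[s,t]/(st-\pi))/\Gm]$, with weights $1$ and $-1$. A morphism $\ST_R\to\cX$ is a \emph{bridge} between the two $R$-points $\{s\neq0\}$ and $\{t\ne0\}$. Its restriction to $\{t=0\}$ is a filtration of the special fiber of the first.

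Following \cite{AHH}, $\cX$ is \emph{S-complete} if any two $R$-points, with an isomorphism between their generic fibers, are joined by a bridge. It is \emph{$\Theta$-reductive} if any filtration of the generic fiber of an $R$-point extends over $R$. We require this only for $R$ essentially of finite type over $k$. Both extensions are unique, because the diagonal is affine. A stack of finite type has a separated good moduli space if and only if it satisfies both conditions \cite[Theorem A]{AHH}, and it is then locally reductive.

\section{Charts and S-equivalence}\label{sec_charts}
In this section $\cX$ is locally reductive. We show that several kinds of data can be lifted to one affine quotient stack. The main results are Propositions \ref{prop_lift} and \ref{prop_tail}.

\subsection{Lifting to charts}
A \emph{chart} is an affine \'etale morphism $\cW=[W/\GL_N]\to\cX$, with $W$ affine of finite type. By the main theorem of \cite{AHR}, every $k$-point with reductive stabilizer is in the image of a chart. Images of charts are open, so charts cover $\cX$. Taking disjoint unions, any quasi-compact open substack lies in the image of one chart.

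The stack $\cW$ is S-complete, by the Cartan decomposition. The filtrations of a point of $\cW$ are parametrized by closed subschemes of flag varieties, so they extend over any valuation ring. A lift of $\cY\to\cX$ to $\cW$ is a section of a separated \'etale morphism. If $\cY$ is connected, it is therefore determined by its value at one point. The next lemma is standard.

\begin{Lemma}\label{lm_hensel}
Let $R$ be a henselian local ring. Assume that either
\begin{enumerate}
\item $R$ is noetherian, $\cY$ is of finite type over $R$ with good moduli space $\spec(R)$, and $\cY_0$ is the residual gerbe of its closed point; or
\item $\cY$ is a proper Deligne--Mumford stack of finite presentation over $R$, and $\cY_0$ is its reduced closed fiber.
\end{enumerate}
If $\cE\to\cY$ is affine and \'etale, every section over $\cY_0$ extends uniquely to $\cY$.
\end{Lemma}
\begin{proof}
By approximation we can assume that $R$ is noetherian. By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB}, $\cE$ is open in a stack $\cY'$ finite over $\cY$. The good moduli space of $\cY'$ in case (1), and its Stein factorization in case (2), is finite over $R$. It is thus a disjoint union of local schemes. Hence the connected components of $\cY'$ correspond to those of $\cY'_0=\cY'\times_\cY\cY_0$.

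The section is open and closed in $\cY_0'$, so it is cut out by an open and closed substack $\cY''\subseteq\cY'$. The closed set $\cY''\smallsetminus\cE$ misses $\cY_0'$, so it is empty. Then $\cY''\to\cY$ is finite \'etale of degree one.
\end{proof}

If $\cY_0=BH$ with $H$ connected, over a separably closed field, a section over $\cY_0$ is just a point of the fiber. In particular, for $R$ strictly henselian, a morphism from $\Theta_R$ or $\ST_R$ to $\cX$ lifts to any chart, with any prescribed lift of the closed point.

\begin{Prop}\label{prop_lift}
Let $B$ be the spectrum of a normal, strictly henselian local domain containing $k$, with fraction field $K$.
\begin{enumerate}
\item If $\cX$ is S-complete, two $B$-points of $\cX$ and an isomorphism between them over $K$ lift together to some chart.
\item If $\cX$ is $\Theta$-reductive, a $B$-point $u$ of $\cX$ and a filtration $F$ of $u_K$ lift together to some chart.
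\end{enumerate}
\end{Prop}
\begin{proof}
The ring of $B$ is a union of normal finitely generated $k$-algebras. So the data come from a normal variety $Y$ dominated by $B$, the isomorphism or the filtration being defined over a dense open $Y^\circ\subseteq Y$. The map $B\to Y$ factors through any \'etale $Y$-scheme whose image contains that of the closed point. It therefore suffices to treat the henselization $B=Y^h$ of $Y$ at a closed point $y$. This scheme is irreducible, since $Y$ is normal. Choose a henselian smooth curve germ $\spec(R)\to Y^h$ through $y$, whose generic point $\xi$ lies over $Y^\circ$.

(1) The two $R$-points are joined by a bridge, which lifts to a chart by Lemma \ref{lm_hensel}. The lifts of its two ends extend to $Y^h$, which is strictly henselian. Over $Y^\circ$ they are sections of the same morphism. They agree at $\xi$, hence everywhere.

(2) The filtration extends to $\Theta_R$, and this extension lifts to a chart. As before we get a lift $\tilde u$ of $u$, and over $\xi$ a compatible lift of $F$. By Lemma \ref{lm_hensel}, $F$ has a compatible lift over the strict henselization of $Y^h$ at $\xi$, and so over a separable closure of $K$. This lift is determined by $\tilde u$, so it descends to $K$.
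\end{proof}

\begin{Remark}\label{rmk_curve}
The proof uses the hypothesis for only one curve germ through $y$. This germ can be replaced by a finite cover, and its generic point can be chosen in any dense open subset of $Y$. Conversely, the conclusions imply S-completeness and $\Theta$-reductivity for all DVRs: pass to the strict henselization, extend in the chart, and descend by uniqueness.
\end{Remark}

\subsection{S-trivial tails}
In this subsection $\cX$ is also S-complete and $\Theta$-reductive.

\begin{Lemma}\label{lm_sequiv}
\begin{enumerate}
\item For $x,y\in\cX(\Omega)$ the following are equivalent: they are S-equivalent; their closures in $\cX_\Omega$ meet; they have lifts to a chart with the same image in $W\git\GL_N$; they have filtrations with isomorphic centers.
\item Let $V\supseteq k$ be a valuation ring with algebraically closed fraction field. If two $V$-points of $\cX$ have S-equivalent generic fibers, they have S-equivalent special fibers.
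\end{enumerate}
\end{Lemma}
\begin{proof}
(1) If the closures meet at $z$, lift $z$ to a chart, and lift $x,y$ to generizations of that lift. These have the same image in $W\git\GL_N$. Two such points have filtrations centered at the closed point of their fiber, by the Hilbert--Mumford criterion. Filtrations with isomorphic centers in turn make the closures meet. So the last three conditions agree, and we must show that they are transitive.

It suffices to show that the centers of two filtrations $F_1,F_2$ of a point $y$ have intersecting closures. Apply Proposition \ref{prop_lift}(2) to the henselization of $\bA^1_\Omega$ at $0$, with $u=F_1$ and $F=F_2$. The fiber of the chart over $y$ is a finite set of $\Omega$-points, so the generic fiber of the lift of $u$ is one of them, say $\tilde y$. The lifts of both centers have the same image in $W\git\GL_N$ as $\tilde y$.

(2) Choose filtrations of the generic fibers with isomorphic centers. By Proposition \ref{prop_lift}(2) they extend over $V$. The centers of the extensions are generically isomorphic $V$-points. By Proposition \ref{prop_lift}(1) they have lifts with the same image in $W\git\GL_N$, so their special fibers are S-equivalent.
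\end{proof}

In particular, S-equivalence is insensitive to extensions of $\Omega$.

\begin{Prop}\label{prop_tail}
Let $T$ be a smooth twisted curve over $\Omega$ of genus $0$, with at most one stacky point. A morphism $T\to\cX$ is S-trivial if and only if it lifts to a chart.
\end{Prop}
\begin{proof}
A lift is contracted in the affine scheme $W\git\GL_N$, which gives one implication.

For the other, call \emph{cone} a reduced stack $\cN=[M/H]$ of finite type over $\Omega$ such that $M$ is affine, $H$ is connected reductive, $\cO(M)^H=\Omega$, and $M$ has a fixed point, the vertex. Every geometric point of a cone has a filtration centered at the vertex. By Lemma \ref{lm_hensel}, a morphism $\cN\to\cX$ lifts to a chart as soon as the vertex does. By Luna's slice theorem, a reduced fiber of $\cW_\Omega\to W_\Omega\git\GL_N$ has the form $[M/H']$, with $H'$ the stabilizer of its closed point. It therefore has a finite \'etale cover by the cone $[M/(H')^\circ]$.

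Let $T\to\cX$ be S-trivial, and let $\bar K$ be an algebraic closure of the function field of $T$. The geometric generic point is S-equivalent to a point defined over $\Omega$. By Lemma \ref{lm_sequiv}(1), it lifts to a fiber of a chart over an $\Omega$-point, and hence to a cone. So there are a finite cover $P\to T$ by a smooth proper connected curve, a dense open $P^\circ\subseteq P$, and a factorization $P^\circ\to\cN\to\cX$ through a cone.

We claim that, after changing the cone, any given $p\in P$ can be added to $P^\circ$. Let $V$ be a valuation ring of $\bar K$ centered at $p$. Let $F$ be a filtration in $\cN$ of the geometric generic point, centered at the vertex. By Proposition \ref{prop_lift}(2), $\spec(V)\to\cX$ and $F$ lift together to a chart $\cW$. The center of the lifted filtration is a lift of the vertex, so it determines a lift $\cN\to\cW$ compatible with that of $F$. The induced lift of $P^\circ$ extends over $V$, hence over $p$. Now $\cN$ maps to a reduced fiber of $\cW$. By Lemma \ref{lm_hensel} it factors through the cone $\cN'$ covering that fiber. As this cover is finite, $P^\circ\to\cN'$ extends over $p$. This proves the claim.

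After finitely many steps $P^\circ=P$, so $P$ lifts to a chart $\cW$. Its image in $T\times_\cX\cW$ is a connected component which is finite \'etale over $T$. It has degree one, because $T$ contains the simply connected curve $\bA^1$ as a dense open substack.
\end{proof}

\subsection{Extension over valuation rings}
Let $V$ be a henselian valuation ring of finite rank with fraction field $K$, and let $U$ be a smooth curve over $V$. An open subset $j\colon U^\circ\hookrightarrow U$ is \emph{big} if it contains $U_K$ and is dense in every fiber. The following form of Hartogs' theorem is known for vector bundles; see \cite{GR}.

\begin{Lemma}\label{lm_hartogs}
Let $U^\circ\subseteq U$ be big.
\begin{enumerate}
\item An extension to $U$ of a morphism $U^\circ\to\cX$ is unique up to a unique isomorphism. Its existence can be checked on an fppf cover of $U$.
\item Every morphism $U^\circ\to[W/\GL_N]$, with $W$ affine, extends to $U$.
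\end{enumerate}
\end{Lemma}
\begin{proof}
We can assume that $U$ is affine. A function on $U^\circ$ has the form $a/\varpi$, with $a\in\cO(U)$ and $\varpi\in V$. Then $a$ vanishes on $U^\circ\otimes V/\varpi$, which is schematically dense in $U\otimes V/\varpi$. So $\varpi$ divides $a$, and $j_*\cO_{U^\circ}=\cO_U$. This equality survives flat base change. As the diagonal of $\cX$ is affine, (1) follows.

For (2) we work near a point $p\notin U^\circ$. Localizing $V$, we can assume that $p$ lies in the closed fiber. Let $E$ be the given vector bundle on $U^\circ$. After shrinking $U$, there is a function $f$, nonzero on the closed fiber, such that $U_f\subseteq U^\circ$ and $E|_{U_f}$ is trivial. Since $V$ is henselian, we can also assume that $\{f=0\}$ is finite and flat over $V$.

For some $a$ we have $f^a\cO_{U_K}^N\subseteq E_K\subseteq f^{-a}\cO_{U_K}^N$. The image of $f^{-a}\cO_U^N$ in $f^{-a}\cO_{U_K}^N/E_K$ is finitely generated and torsion-free over $V$, hence free. So the kernel $E'$ of the map to this image is finitely presented and $V$-flat, with torsion-free fibers. It is therefore a vector bundle, and it agrees with $E$ on the big open subset $U_f\cup U_K$. The section of the associated $W$-bundle extends because $W$ is affine. By (1), the resulting morphism extends the given one.
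\end{proof}

\section{Stable quasimaps and their limits}\label{sec_qmaps}
In this section $\cX$ is locally reductive, S-complete and $\Theta$-reductive, and $\cQ=\cQ_{g,n}(\cX,\cX_\dm)$. We prove Theorem \ref{teo_main}(1).

\subsection{The stack of stable quasimaps}
\begin{Lemma}\label{lm_purity}
Let $U$ be a smooth curve over a DVR, and let $q$ be a closed point of the special fiber. Suppose that $\phi\colon U\to\cX$ maps $U\smallsetminus\{q\}$ to $\cX_\dm$, and that the induced map to $X_\dm$ extends over $q$. Then $\phi(q)\in\cX_\dm$.
\end{Lemma}
\begin{proof}
By the purity lemma \cite[Lemma 2.4.1]{AV}, the restriction of $\phi$ extends to a morphism $U\to\cX_\dm$. This is isomorphic to $\phi$, because the diagonal of $\cX$ is affine.
\end{proof}

Let $\phi$ be a quasimap over an algebraically closed field. Taking roots at the base points $b_1,\ldots,b_r$, the restriction of $\phi$ to their complement extends to a representable morphism $u\colon\cC'\to\cX_\dm$. We call $u$, with the markings $\Sigma_i$ and $b_j$, the \emph{regularization} of $\phi$. If $u$ is constant on a component, then $\phi$ is S-trivial on it, and is either constant or has a base point there. Hence the regularization of a stable quasimap is a twisted stable map.

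\begin{Prop}\label{prop_open}
$\cQ$ is a quasi-separated Deligne--Mumford stack, locally of finite type.
\end{Prop}
\begin{proof}
Twisted curves with a morphism to $\cX$ form an algebraic stack, locally of finite type, with quasi-compact and separated diagonal \cite{Ols}, \cite[Theorem 1.2]{HR}. Quasimaps form an open substack of it. We show that stability is constructible and preserved by generization, hence open.

Over a base of finite type, after stratifying and passing to finite covers, the irreducible components of the fibers form families. Constancy on a component is a constructible condition. S-triviality of a component with $\deg\omega^{\log}<0$ is an open condition, by Proposition \ref{prop_tail} and Lemma \ref{lm_hensel}(2). So stability is constructible.

Now take a family over a DVR, and let $T$ be a geometrically irreducible component of the generic fiber which violates stability. The special fiber $T_0$ of its closure is a union of components, of the same total $\omega^{\log}$-degree as $T$. Suppose that $T$ is S-trivial of negative degree. Any two geometric points of $T_0$ are limits of a pair of points of $T$, by flatness. So $T_0$ is S-trivial by Lemma \ref{lm_sequiv}(2), and it has a component of negative degree. Suppose instead that $T$ is constant of degree $0$. By Lemma \ref{lm_purity} there are no base points on $T_0$. So $T_0$ is constant, and it has a component of degree at most $0$. In both cases the special fiber is unstable.

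Finally, an automorphism of a stable quasimap induces one of the marked stable map $C\to X_\dm$ underlying its regularization. A twisted curve has finitely many automorphisms over its coarse space. The automorphisms of $\phi$ over the identity of $\cC$ inject into the finite stabilizers of the generic points. So the automorphism groups are finite, and they are reduced in characteristic $0$.
\end{proof}

In the next two propositions we can assume that the generic fiber is smooth. Indeed, normalizing along its nodes and marking their preimages does not affect stability. The nodes map to $\cX_\dm$, whose rigidified inertia stack is separated, so the gluing data extend uniquely to the limit. The pieces are then glued as in \cite[Appendix A]{AGV}.

\subsection{Uniqueness of limits}
\begin{Prop}\label{prop_sep}
$\cQ$ is separated.
\end{Prop}
\begin{proof}
Let $\phi_i\colon\cC_i\to\cX$, for $i=1,2$, be stable quasimaps over a complete DVR with algebraically closed residue field, with the same smooth generic fiber. After a finite base change there is a nodal marked model $C$ with birational morphisms $c_i\colon C\to C_i$. We can assume that no component with $\deg\omega^{\log}\le0$ is contracted by both morphisms, since such a component can be contracted in $C$.

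\textbf{Step 1.} Each $c_i$ is an isomorphism over the smooth unmarked points of $C_i$.

Suppose that $E=c_1^{-1}(p)$ is a curve. It is a tree of rational curves. Its $\omega^{\log}$-degree is $-1$ if $p$ is smooth and unmarked, and $0$ otherwise. Let $T\subseteq E$ be any component of degree at most $0$. Its image $T_2$ in $C_2$ is a curve, whose $\omega^{\log}$-degree is at most that of $T$. For each geometric point $t$ of $T_2$, a valuation of the function field of $C$ centered on $T$ above $t$ exhibits $\phi_2(t)$ and $\phi_1(p)$ as limits of the same point. By Lemma \ref{lm_sequiv}(2), $\phi_2|_{T_2}$ is S-trivial. Stability now forces both $T_2$ and $T$ to have degree $0$. So $E$ has no component of negative degree, and $p$ is a node or a marking. The same argument applies to $c_2$.

\textbf{Step 2.} Each $c_i$ is an isomorphism.

With the notation of Step 1, we have $\phi_1(p)\in\cX_\dm$. So $\phi_1$ induces a morphism from a neighborhood of $E$ to $X_\dm$, which contracts $E$. Near a smooth unmarked point $q\in T_2$ we have $C_2=C$, by Step 1. There $\phi_2$ maps a punctured neighborhood of $q$ to $\cX_\dm$ and lifts that morphism. By Lemma \ref{lm_purity}, $q$ is not a base point. Hence $\phi_2|_{T_2}$ is constant, which contradicts stability.

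\textbf{Step 3.} The quasimaps are isomorphic.

Let $C^\circ\subseteq C$ be the complement of the two base loci. The two maps $C^\circ\to X_\dm$ agree. Over $C^\circ$, each $\cC_i$ is normal and finite over $C^\circ\times_{X_\dm}\cX_\dm$, so it is the integral closure of this stack in the common generic fiber. The isomorphism thus extends over $C^\circ$. It extends over the remaining points by Lemma \ref{lm_hartogs}(1).
\end{proof}

\subsection{Existence of limits}
\begin{Prop}\label{prop_exist}
Let $K$ be an algebraically closed field of finite transcendence degree over $k$, and let $V\supseteq k$ be a valuation ring of $K$. Every stable quasimap $\phi_K$ over $K$ extends to a family of stable quasimaps over $V$.
\end{Prop}
\begin{proof}
The ring $V$ is strictly henselian of finite rank.

\textbf{Step 1.} We extend the regularization of $\phi_K$ to a twisted stable map $u\colon\cC'\to\cX_\dm$ over $V$.

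The stack of twisted stable maps to $\cX_\dm$ is proper over that of stable maps to $X_\dm$ \cite[\S4]{AOV}. So it suffices to extend $C_K\to X_\dm$. Apply Chow's lemma to the closure of its image in $X_\dm$. The curve lifts to the resulting projective variety, where a stable limit exists. Then compose with the map to $X_\dm$ and stabilize. A similar reduction is in \cite{OW}.

Let $\cC$ be obtained from $\cC'$ by forgetting the stack structure along the markings $b_j$. The morphisms $u$ and $\phi_K$ define a morphism $\phi$ on $(\cC\smallsetminus\bigcup b_j)\cup\cC_K$.

\textbf{Step 2.} The morphism $\phi$ extends to $\cC$.

Let $U\to\cC'$ be an \'etale neighborhood of the closed point of $b_j$, in which the preimage of $b_j$ is a section $b$. Since $U\to\cC$ is flat, it suffices by Lemma \ref{lm_hartogs}(1) to extend $\phi$ over $U$.

Let $R$ be the henselized local ring of $U_K$ at $b_K$. The $R$-points $u$ and $\phi_K$ are joined by a bridge, which restricts to a filtration $F$ of $u(b_K)$. By Proposition \ref{prop_lift}(2), $u|_b$ and $F$ lift together to a chart $\cW$. Replacing $U$ by an \'etale neighborhood of $b$, we extend the lift of $u|_b$ to a lift $\tilde u$ of $u$. By Lemma \ref{lm_hensel}, the lift of $F$ extends to the bridge. One end of the lifted bridge is $\tilde u$. The other is a lift of $\phi_K$ over $R$, equal to $\tilde u$ at the generic point. Thus $\phi$ lifts to $\cW$ on the big open subset $(U\smallsetminus b)\cup U_K$, and Lemma \ref{lm_hartogs}(2) applies.

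We now have a family of quasimaps. Its base locus is closed, so it equals $\bigcup b_j$. As $u$ is stable, the following holds:
\begin{itemize}
\item[$(*)$] $\phi$ is not constant on any component of the special fiber with $\deg\omega^{\log}\le0$.
\end{itemize}

\textbf{Step 3.} We contract the S-trivial tails.

Let $T$ be a component of the special fiber which has negative $\omega^{\log}$-degree and is S-trivial. By Proposition \ref{prop_tail} it lifts to a chart $\cW$. If $T$ were the whole fiber, then $\cC$ would lift by Lemma \ref{lm_hensel}(2), and $\phi_K$ would be unstable. So $T$ is unmarked and contains exactly one node.

Add auxiliary sections through the other components and stabilize. This gives a morphism $c\colon C\to\bar C$ of nodal curves over $V$, which on the special fiber contracts only $T$, to a smooth unmarked point $p$. Let $Z\subseteq\bar C$ be the closed set over which $c$ is not an isomorphism. It misses the generic fiber, and all its points specialize to $p$. Let $\bar\cC$ be the twisted curve equal to $\cC$ away from $Z$ and to $\bar C$ near $Z$.

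By Lemma \ref{lm_hensel}(2), the lift of $T$ extends to the preimage in $\cC$ of an \'etale neighborhood of $p$. By Lemma \ref{lm_hartogs}, $\phi|_{\bar\cC\smallsetminus Z}$ then extends to a family of quasimaps $\bar\phi\colon\bar\cC\to\cX$.

We claim that $p$ is a base point of $\bar\phi$. Otherwise, near a smooth point of $T$, the open set where both $\phi$ and $\bar\phi\circ c$ land in $\cX_\dm$ is dense in every fiber. The generic isomorphism between the two maps extends over this set, since it is normal and $\cX_\dm$ has finite diagonal. By Lemma \ref{lm_hartogs}(1) the two maps agree on the smooth locus of $T$. So $\phi|_T$ is constant, contrary to $(*)$.

The component through $p$ is the only one whose $\omega^{\log}$-degree has changed, so $\bar\phi$ satisfies $(*)$. After finitely many contractions the special fiber is stable. The whole family is then stable, by Proposition \ref{prop_open}.
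\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_main}(1)]
Let $\mathcal Z$ be an irreducible component of $\cQ$, and let $\xi\colon\spec(K)\to\mathcal Z$ be its generic point, with $K$ an algebraic closure of the function field. Write $\mathcal Z$ as an increasing union of quasi-compact open substacks $\mathcal Z_i$. Consider the Zariski--Riemann space of valuation rings $V\supseteq k$ of $K$. Those $V$ for which $\xi$ extends to $\spec(V)\to\mathcal Z_i$ form an open subset, because an extension descends to a finitely generated subalgebra of $V$. These subsets cover the space by Proposition \ref{prop_exist}. The space is quasi-compact, so one index $i$ suffices.

Every point of $\mathcal Z$ is the closed point of an extension of $\xi$ over some $V$, and such extensions are unique by Proposition \ref{prop_sep}. Hence $\mathcal Z=\mathcal Z_i$ is of finite type. It is proper by the valuative criterion.
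\end{proof}

\section{Polarized targets and applications}\label{sec_pol}
We keep the assumptions of Section \ref{sec_qmaps} and prove Theorem \ref{teo_pol}. We then deduce Corollaries \ref{cor_enl} and \ref{cor_cy}.

\subsection{Boundedness}
The \emph{weight} $\wt(F)$ of a line bundle $\cL$ on a filtration $F$ of a $k$-point is the integer $w$ with $F^*\cL\cong\cO_\Theta(w\cdot0)$.

\begin{Def}\label{def_pol}
A line bundle $\cL$ on $\cX$ is a \emph{polarization} if:
\begin{enumerate}
\item a positive power of $\cL|_{\cX_\dm}$ descends to an ample line bundle on $X_\dm$;
\item every nontrivial filtration of a $k$-point of $\cX_\dm$ has positive weight;
\item for each $w$, those of weight at most $w$ land in a quasi-compact open substack of $\cX$.
\end{enumerate}
The last condition is automatic if $\cX$ is of finite type.
\end{Def}

\begin{proof}[Proof of Theorem \ref{teo_pol}]
Degrees are locally constant in families. By Theorem \ref{teo_main}(1), properness follows once the stable quasimaps over $k$ of degree at most $d$ are shown to form a bounded family. Let $m$ be a common multiple of the orders of the stabilizers of $\cX_\dm$.

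\textbf{Step 1.} The regularizations are bounded.

Let $u$ be the regularization of $\phi$, and let $b$ be a base point. Adjoin an $m$-th root of a uniformizer to $\cO^h_{C,b}$, obtaining a DVR $R_b$. Both $u$ and $\phi$ define $R_b$-points, and the bridge between them restricts to a filtration $F_b$ of $u(b)$. It is nontrivial, since its center is a specialization of $\phi(b)$. A generator of $u^*\cL$ defines a rational section of $\cL$ on the bridge, with divisor $\wt(F_b)\{s=0\}$. Therefore
\[
\deg\phi^*\cL=\deg u^*\cL+\frac1m\sum_b\wt(F_b).
\]
So there are at most $md$ base points, each $\wt(F_b)$ is at most $md$, and $\deg u^*\cL\le d$. The maps $u$ are bounded by \cite[Theorem 1.4.1]{AV}.

\textbf{Step 2.} The modifications at the base points are bounded.

By Definition \ref{def_pol}(3) and Lemma \ref{lm_hensel}, all these bridges lift to one chart $\cW=[W/\GL_N]$. Write $\cW=[W'/G]$, where $G=\GL_N\times\Gm$ and $W'\to W$ is the $\Gm$-torsor of $\cL$. Embed $W'$ in a representation of $G$ and fix a maximal torus. A lift of $F_b$ is given by a point $x\in W'$ over $\cX_\dm$ and a cocharacter $\lambda$ of the torus for which $\lim_{t\to0}\lambda(t)x$ exists.

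For fixed $x$, such cocharacters are the lattice points of a rational polyhedral cone, and only finitely many cones occur as $x$ varies. The weight is a linear function of $\lambda$, positive on the nonzero lattice points of the cone by Definition \ref{def_pol}(2). So only finitely many $\lambda$ have weight at most $md$.

The two ends of the lifted bridge give vector bundles $E,E'$ over $R_b$, in relative position given by $\lambda$. Hence $f^aE\subseteq E'\subseteq f^{-a}E$, where $f$ is a uniformizer and $a$ is independent of $\phi$ and $b$.

\textbf{Step 3.} We construct a bounding family.

Let $S$ be a scheme of finite type carrying a family $u\colon\cC'\to\cX_\dm$ which contains all the regularizations. Define $\cC$ by forgetting the stack structure along the $b_j$. After an \'etale cover of $S$, we can choose smooth curves $U_j\to\cC'$ over $S$, flat and quasi-finite over $\cC$, with sections $\{f_j=0\}$ such that $f_j^m$ is an equation for the preimage of $b_j\subseteq\cC$.

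Replace $S$ by the \'etale $S$-scheme of lifts to $\cW$ of the restrictions of $u$ to these sections. Passing to \'etale neighborhoods of the sections, we lift $u$ on $U_j$ and get vector bundles $E_j$. The bundles $E_j'$ with $f_j^aE_j\subseteq E_j'\subseteq f_j^{-a}E_j$ are parametrized by a Quot scheme of finite type.

On this scheme we impose two conditions. First, the section of the $W$-bundle of $E_j'$ must extend across $\{f_j=0\}$. This gives a morphism $U_j\to\cX$. Second, its descent datum on $U_j\times_\cC U_j$, defined away from $b_j$, must extend. Each condition asks that a section of an affine morphism extend across a Cartier divisor which is finite and flat over the base. It is therefore closed, being the vanishing of the polar parts of finitely many functions. Over the resulting scheme of finite type, fppf descent gives a morphism $\cC\to\cX$. By Step 2, every $\phi$ occurs in this family.

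\textbf{Step 4.} The obstruction theory.

Let $\cX$ be smooth, and let $\rho$ be the projection from the universal curve. By \cite{Web}, $(R\rho_*\phi^*\mathbb T_\cX)^\vee$ is an obstruction theory relative to the smooth stack of twisted curves. The complex $\mathbb T_\cX$ is perfect in degrees $[-1,0]$. On each fiber, $H^{-1}(\phi^*\mathbb T_\cX)$ is torsion-free and vanishes at the generic points, so it is zero. Hence $R\rho_*\phi^*\mathbb T_\cX$ is perfect in degrees $[0,1]$.
\end{proof}

\subsection{Applications}
\begin{Lemma}\label{lm_pol}
Let $\cX$ be of finite type, with a projective good moduli space $X$. If $\cX_\dm$ is the semistable locus over $X$ of a line bundle $\cL$, then $(\cX,\cX_\dm)$ has a polarization.
\end{Lemma}
\begin{proof}
A power of $\cL$ descends to a line bundle on $X_\dm$ which is ample over $X$ \cite[Theorem 11.5]{Alp}. Twisting by an ample bundle from $X$ gives Definition \ref{def_pol}(1), and does not change weights.

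Let $F$ be a filtration of $x\in\cX_\dm(k)$. It lies over a point of $X$. Over an affine neighborhood of that point, some $\cL^j$ has a section $\sigma$ with $\sigma(x)\ne0$. Then $j\wt(F)$ is the order of $F^*\sigma$ at $0$, so it is nonnegative. If it is zero, $F$ lands in $\cX_\dm$ and is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_enl}]
By \cite[Theorem 1.7]{DLI}, which needs no quotient presentation, $\cX$ is open in $\widetilde\cX$ and both have good moduli space $X$. Moreover $\widetilde\cX_\dm$ is the semistable locus over $X$ of a line bundle, is Deligne--Mumford and proper over $X$, and contains $\cU$. The conditions imposed on the maps are open. Now apply Theorem \ref{teo_main}(1), Lemma \ref{lm_pol} and Theorem \ref{teo_pol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cy}]
By \cite[Theorem 1.1]{ABB}, the stack of boundary polarized Calabi--Yau pairs is locally of finite type with affine diagonal, and is S-complete and $\Theta$-reductive for DVRs essentially of finite type. By \cite[Theorem 6.5]{ABB}, the identity components of its stabilizers are tori. These properties pass to closed substacks, so Theorem \ref{teo_main}(1) applies.
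\end{proof}

\section{The converse}\label{sec_conv}
In this section we assume only that $\cX_\dm$ is dense and that stable limits exist. We prove Theorem \ref{teo_main}(2) and Corollary \ref{cor_ft}, by converting stable limits into an extension property on surfaces.

\begin{Lemma}\label{lm_surface}
Let $p$ be a closed point of a smooth surface $S$ over $k$, and let $v\colon S\smallsetminus\{p\}\to\cX$ map the generic point to $\cX_\dm$. Then $v$ extends to $S$ in each of the following cases:
\begin{enumerate}
\item $v$ is generically isomorphic to a morphism $u\colon S\to\cX_\dm$;
\item $v$ is generically isomorphic to a morphism $u\colon S\to\cX$, and $\cX$ is locally reductive and S-complete;
\item every quasimap to $\cX$ is S-trivial on each component.
\end{enumerate}
\end{Lemma}
\begin{proof}
Near $p$, view $S$ as a smooth family of curves over a curve germ $\spec(R)$. We choose the fibration so that $v$ maps the generic point of the special fiber to $\cX_\dm$. After a finite base change, stable modification \cite{Tem} gives a proper nodal curve $C$ over $R$, with smooth geometrically connected generic fiber, containing a neighborhood of $p$.

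Mark the points of the generic fiber where $v$ is not defined, and take roots there so that $v$ extends with values in $\cX_\dm$. These markings do not specialize to $p$. Blowing up away from $p$ and adding general markings, we make $C$ a stable marked curve with no marking through $p$. Its generic fiber carries a stable quasimap. Let $\phi\colon\cC'\to\cX$ be a stable limit, and let $C'\to C$ be the stabilization of its coarse curve.

If $C'\to C$ is not an isomorphism over $p$, the fiber over $p$ has a component $T$ of negative $\omega^{\log}$-degree. In case (1), the generic point of $T$ maps to $u(p)$, since $\cX_\dm$ is separated. So all points of $T$ map to specializations of $u(p)$. In case (2), the image of each geometric point of $T$ has a common specialization with $u(p)$, by Proposition \ref{prop_lift}(1) applied to a valuation centered at that point. So in all three cases $\phi|_T$ is S-trivial, a contradiction.

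Thus $\phi$ is defined near $p$ on the base change of $S$. It agrees with $v$ on the generic fiber, and then on a punctured neighborhood of $p$, because $\cX_\dm$ is separated. By uniqueness, this extension descends along the flat base change.
\end{proof}

\begin{Cor}\label{cor_generic}
Let $R$ be the local ring of a smooth curve over $k$. Two $R$-points of $\cX$ with isomorphic generic fibers in $\cX_\dm$ are joined by a bridge after a finite extension of $R$.
\end{Cor}
\begin{proof}
After a finite extension, the generic fiber extends to an $R$-point $u$ of $\cX_\dm$. Apply Lemma \ref{lm_surface}(1) to $\spec(R[s,t]/(st-\pi))$. The extension is $\Gm$-equivariant by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_main}(2)]
By Remark \ref{rmk_curve}, it suffices to check both conditions for local rings $R$ of smooth curves, and we may pass to finite extensions. Let $K$ be the fraction field of $R$.

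\textbf{Step 1.} $\cX$ is S-complete. (For stacks of finite type, compare \cite[Proposition 4.21]{Ar}.)

Let $u_1,u_2\in\cX(R)$, with an isomorphism $\gamma$ over $K$. We can assume that both factor through a smooth morphism $Z\to\cX$ with $Z$ affine. Let $Y^\circ$ be the normalization of an irreducible component of $Z\times_\cX Z$ containing $\gamma$. Embed it as a dense open subset of a normal variety $Y$, proper over $Z\times Z$. After a finite extension, $\gamma$ defines an $R$-point of $Y$. Let $y$ be its closed point.

The preimage of $\cX_\dm$ in $Y^\circ$ is dense. So Corollary \ref{cor_generic} supplies the one bridge used in the proof of Proposition \ref{prop_lift}(1) at $y$. Hence $u_1,u_2$ and $\gamma$ lift to a chart over $R^h$, and the bridge exists there.

\textbf{Step 2.} $\cX$ is $\Theta$-reductive.

Let $R=\cO_{D,p}$ for a smooth curve $D$. Let $u_0\in\cX(R)$, and let $F$ be a filtration of its generic fiber. We can assume that $u_0$ factors through $Z$ as above, and that $F$ lifts to a chart $[W/\GL_N]$. There it is given by a point $x\in W(K)$ and a cocharacter $\lambda$. Embed $W$ in a representation, and let $M$ exceed the absolute values of the weights of $\lambda$ on it.

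The preimage of $\cX_\dm$ in $Z\times_\cX W$ is dense. After extending $K$, there is therefore a smooth pointed $K$-curve $(\Gamma,o)$ mapping to $Z\times_\cX W$, with $o\mapsto(u_0,x)$ and with generic point over $\cX_\dm$. Passing to a ramified cover, we can assume that this map is constant modulo $f^M$, where $f$ is a uniformizer at $o$. Denote by $\gamma$ its component in $W$.

Spread $\Gamma$ out to a smooth surface $S$ in which the closure of $o$ is $D$. After blowing up points and shrinking around $p\in D$, the rational map $S\dashrightarrow Z$ is a morphism. We obtain $u\colon S\to\cX$ with $u|_D=u_0$. Define $v$ on a punctured neighborhood of $p$ to be $u$ away from $D$, and $\lambda(f)\gamma$ at the generic point of $D$. By the choice of $M$, the expression $\lambda(s)\gamma$ is regular on $\{st=f\}$. It is the bridge between $u$ and $v$ over $\cO_{S,D}$, and its restriction to $\{t=0\}$ is $F$.

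By Step 1 and Lemma \ref{lm_surface}(2), $v$ extends over $p$. By Proposition \ref{prop_lift}(1), $u$ and $v$ lift together to a chart over the henselization of $S$ at $p$. This chart is S-complete, so the bridge lifts as well. Thus $u_0$ and $F$ lift together to the chart, and $F$ extends there.
\end{proof}

\begin{Lemma}\label{lm_red}
The stabilizer $G$ of a closed point $z\in\cX$ is reductive.
\end{Lemma}
\begin{proof}
Let $H\subseteq G$ be a maximal torus. By the main theorem of \cite{AHR}, there is an affine smooth morphism $[W/H]\to\cX$, with $W$ affine, such that the preimage of $BG$ is $[w/H]$ for a fixed point $w$. In the affine groupoid $\mathcal R=W\times_\cX W$, the fibers of the source and target maps over $w$ both equal $G$. Moreover, $H\times W\to\mathcal R$ is a closed immersion.

A bridge over $k[[\pi]]$ whose closed point maps to $z$ lifts to $[W/H]$. Indeed, it lifts over $B\Gm$ by the conjugacy of maximal tori. It lifts over the infinitesimal neighborhoods by smoothness and linear reductivity. The formal lift is algebraic by coherent completeness and Tannaka duality \cite{AHR}.

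Let $\bK$ be the field of Puiseux series, with valuation ring $\bO$. If $G$ is not reductive, its unipotent radical has a $\bK$-point $g\notin G(\bO)$. Since $\cX_\dm$ is dense, $g$ is a limit of points $g_i\in\mathcal R(\bK)$ which lie over $\cX_\dm$ and are algebraic over $k(\pi)$. Their sources and targets tend to $w$. For large $i$, Corollary \ref{cor_generic} gives a bridge for $g_i$. Its closed point maps to $z$, because $z$ is closed. Lifting this bridge, we get
\[
g_i=a_i\circ(h_i,x_i)\circ b_i,\qquad a_i,b_i\in\mathcal R(\bO),\quad h_i\in H(\bK),\quad x_i\in W(\bO).
\]

Morphisms of affine varieties preserve bounded sets and are uniformly continuous on them. So the $h_i$ are bounded. The source of $b_i$ and the target of $a_i$ tend to $w$, and $G$ is smooth. Hence there are $a_i',b_i'\in G(\bO)$ whose distances to $a_i,b_i$ tend to $0$. It follows that $x_i\to w$ and $a_i'h_ib_i'\to g$. As $G(\bO)$ is open, $g\in G(\bO)h_iG(\bO)$ for large $i$. Projecting to the reductive quotient of $G$, in which $H$ is a closed subgroup, gives $h_i\in H(\bO)$. Thus $g\in G(\bO)$, a contradiction.
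\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ft}]
Theorem \ref{teo_main}(1) gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is the valuative criterion. Assume (3). Every point specializes to a closed point, so $\cX$ is locally reductive by Lemma \ref{lm_red}. By Theorem \ref{teo_main}(2) and \cite[Theorem A]{AHH}, it has a separated good moduli space $X$. The map $X_\dm\to X$ has dense and closed image, so $X$ is proper.
\end{proof}

\section{Examples}\label{sec_ex}
In this section we prove Theorem \ref{teo_sharp}. The first two examples come from classical non-projective varieties. The third is a new construction.

\subsection{A class which does not bound}
Let $Y$ be a smooth complete toric threefold which is not projective \cite{Oda}. The Cox construction makes $Y=\cX_\dm$ a dense open substack of $\cX=[\bA^r/\Gm^{r-3}]$, whose good moduli space is a point. By the toric Kleiman criterion, no line bundle is positive on all the invariant curves $C_j$. By duality of cones, $\sum a_jC_j$ is numerically trivial for some integers $a_j\ge0$, not all zero.

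Choose a chain of rational curves, marked at both ends, whose components map isomorphically to invariant curves and cover all of them. For each $j$, replace the map on one component over $C_j$ by a map of degree $1+Na_j$, with the same values at the two special points. This gives stable quasimaps whose class does not depend on $N$. They move in families whose dimension tends to infinity with $N$. This proves (1).

\subsection{A connected component which is not proper}
Let $\cX=\cX_\dm$ be the proper algebraic space obtained from $\bP^3$ by identifying a line with a disjoint smooth conic. A cover of degree $e$ of the glued curve lifts to stable maps to $\bP^3$ of degrees $e$ and $2e$. Hence the images of the irreducible stacks $\overline{\mathcal M}_{0,0}(\bP^3,2^i)$ all lie in one connected component of $\cQ_{0,0}(\cX,\cX_\dm)$. Their dimensions are unbounded, which proves (2).

\subsection{A target which is not locally reductive}
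Let $v\colon\bA^2\smallsetminus\{0\}\to\bP^1$ be the projection. We construct an S-complete and $\Theta$-reductive stack $\cX\supseteq\bP^1$ in which all points of $\bP^1$ have a common specialization, but to which $v$ does not extend.

A \emph{test} is a morphism $\tau$ defined on $\cT\smallsetminus\{0\}$, where $\cT$ is $\ST_R$ or $\Theta_R$ for a DVR $R$, and $0$ is the closed point, with ideal $\fm$. We must extend all tests without extending $v$. This is possible because every ideal sheaf on $\cT$ is monomial, in $s,t$ or in $\pi$ and the coordinate of $\bA^1$. The number of ideals containing $\fm^d$ is thus bounded in terms of $d$, which is false on $\bA^2$.

\textbf{Step 1.} The setup.

We construct integral stacks $\cY_n=[W_n/G_n]$ containing $\bP^1$ as a dense open substack, with $W_n$ affine and $G_n$ a product of general linear groups. Tests, as well as $v$, extend uniquely to such a stack. We denote the extensions by $\tau_n$ and $v_n$. Let $Z_n$ be the closure of $v_n(0)$, with reduced structure and ideal $I_n$, and put $\cU_n=\cY_n\smallsetminus Z_n$. The \emph{level} of a test $\tau$ in $\cU_n$ is the least $d$ with $\fm^d\subseteq\tau_n^*I_n$. Here pullbacks of ideals are inverse image ideals.

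Let $\cY_0$ parametrize a line bundle $L$, a bundle $E$ of rank two, and maps $L\to E$ and $\cO^2\to E$. The locus where both maps have maximal rank is $\bP^1$, and $Z_0$ is the locus where $L\to E$ vanishes. Scaling $\cO^2\to E$ to zero, we see that all points of $\bP^1$ specialize to one point of $\cU_0$.

We will construct $\cY_{n+1}\to\cY_n$ with a section over $\cU_n$ which is an open embedding. Then $v_{n+1}$ lifts $v_n$, so $Z_{n+1}$ maps to $Z_n$. It follows that $\cU_n\subseteq\cU_{n+1}$, and that the level of a test does not increase with $n$. We will also arrange that every test in $\cU_n$ of level at most $n$ extends in $\cU_{n+1}$.

\textbf{Step 2.} Ideals which distinguish $v$ from the tests.

Let $x$ be a coordinate on $\bP^1$, viewed as a rational function on $\cY_n$. Let $\fb\neq0$ be its ideal of denominators. Let $e$ be the order of $v_n^*\fb$ at the origin, and let $\fb_e$ be its space of initial forms of degree $e$. For $c\in k$ put
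\[
J_c=(x-c)\fb+I_n^{e+1}.
\]
The function $x$ is homogeneous of degree $0$ on $\bA^2$, and $v_n^*I_n$ vanishes at the origin. So the initial forms of $v_n^*J_c$ in degree $e$ make up $(x-c)\fb_e$. These spaces are pairwise distinct, since a nonconstant rational function cannot preserve a nonzero finite-dimensional space of forms. Hence the $v_n^*J_c$ are pairwise distinct at the origin.

On the other hand, $\tau_n^*J_c\supseteq\fm^{n(e+1)}$ for every test of level at most $n$. By the pigeonhole principle, we can choose ideals $J_1,\ldots,J_r$ among the $J_c$ such that every such test has $\tau_n^*J_i=\tau_n^*J_j$ for some $i\neq j$.

\textbf{Step 3.} The construction of $\cY_{n+1}$.

Choose surjections $F_i\to J_i$ from vector bundles. Consider the stack over $\cY_n$ which parametrizes, for each $i<j$, a complex
\[
K_{ij}\longrightarrow F_i\oplus F_j\longrightarrow\cO,
\]
where the second map is the given one and $K_{ij}$ is a vector bundle of rank $\operatorname{rk}F_i+\operatorname{rk}F_j-1$. It is a quotient of an affine scheme by a product of general linear groups. Over $\cU_n$ the second maps are surjective. So the open locus over $\cU_n$ where the first maps are fiberwise injective is a copy of $\cU_n$. Let $\cY_{n+1}$ be its closure.

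For a test $\tau$ in $\cU_n$, the bundle $\tau_{n+1}^*K_{ij}$ is the kernel of $\tau_n^*(F_i\oplus F_j)\to\cO$, since both are reflexive and they agree away from $0$. Its projections to $\tau_n^*F_i$ and $\tau_n^*F_j$ are both surjective at $0$ exactly when $\tau_n^*J_i=\tau_n^*J_j$ at $0$. The same holds for $v$.

Consider the open substack of $\cY_{n+1}$ where both projections from some $K_{ij}$ are surjective. By Step 2 it does not contain $v_{n+1}(0)$, so it misses $Z_{n+1}$. It contains $\tau_{n+1}(0)$ for every test of level at most $n$. These tests therefore extend in $\cU_{n+1}$.

\textbf{Step 4.} Conclusion.

The stack $\cX=\bigcup\cU_n$ is locally of finite type with affine diagonal, and $\cX_\dm=\bP^1$ is dense in it. A test in $\cX$ lands in some $\cU_n$, and has level at most $n$ once $n$ is large. So it extends, and $\cX$ is S-complete and $\Theta$-reductive. An extension of $v$ would land in some $\cU_n$, which is impossible by the definition of $Z_n$.

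By S-completeness, the image of a base point of a quasimap is S-equivalent to a point of $\bP^1$. All points of $\bP^1$ are S-equivalent, so every quasimap is S-trivial on each component. If stable limits existed, $v$ would extend by Lemma \ref{lm_surface}(3). This proves (3), and completes the proof of Theorem \ref{teo_sharp}.\qed

\end{document}
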